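\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,bm}

\newcommand{\D}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}[1]{\mathrm{e}^{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\claim}[2]{\par\medskip\noindent{\sc #1.} {\it #2}\par\medskip}
\newcommand{\plain}[1]{\par\medskip\noindent{\sc #1.}\ }
\newcommand{\prf}{\noindent{\it Proof.}\ }

\begin{document}

\title{\bf Almost every polyhedral structure, fixed or freely floating, traps no time-harmonic water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider small time-harmonic oscillations of water, of finite or infinite depth, around finitely many three-dimensional bodies, each of which is fixed or floats freely. The classical theorems excluding trapped modes restrict the shape of the whole structure and, for floating bodies, the frequency as well. It is proved that one corner is enough. If a vertical plane touches the immersed part of the structure only at a corner, and the cone of this corner is not exceptional, then no mode is trapped at any frequency, whatever the rest of the structure may be. The exceptional cones are shown to form a null set among polyhedral cones. Consequently, almost every polyhedral structure with a given triangulation has the following properties at all frequencies: (i) it traps no mode, for any depth and any distribution of mass; (ii) none of its forced motions is wave-free. The proof compares the singular expansion of the potential at the corner with John's simple wave component.
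\end{abstract}

\section{Introduction}

The subject of this paper is the uniqueness question in the three-dimensional linear theory of water waves. An ideal heavy fluid (water) moves irrotationally, without surface tension, around a structure made of finitely many bounded rigid bodies. A body may be fixed or float freely, and it may or may not pierce the free surface. A trapped mode is a free time-harmonic oscillation of this system that has finite energy. Uniqueness holds in the scattering and radiation problems exactly when there is no such mode, and one would like to recognise the structures for which this is so at every frequency.

The model is due to John \cite{John1}, who also proved the first general uniqueness theorem \cite{John2}. It requires a connected free surface with no part of the body beneath it. It covers all frequencies if the body is fixed, but only high ones if the body floats freely. Other conditions for fixed obstacles were found by Maz'ya, by Simon and Ursell \cite{SU} and by others (see the monograph \cite{LWW} and the criterion in \cite{MoM}; a recent application to decay in time is \cite{MOT}). Each of them concerns the wetted surface as a whole. For freely floating bodies, John's theorem was developed by Kuznetsov and Motygin \cite{KM,KM1} and, in two dimensions, by Kuznetsov \cite{K}. These results also involve a lower bound for the frequency.

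Some restriction is certainly needed. McIver \cite{M} found a mode trapped by two fixed cylinders, and McIver and Newman \cite{MN} computed three-dimensional trapping structures without axial symmetry. Kuznetsov and Motygin \cite{KM2} proved that, for each frequency and each $N\ge2$, some system of $N$ freely floating axisymmetric bodies traps a mode. All these shapes are specially designed, and one expects that a structure taken at random traps nothing. However, Fredholm theory shows only that the trapping frequencies of a given structure are isolated (see \cite{Beale,LWW}). It does not show that there are none.

Our aim is to prove that this expectation is correct for polyhedral structures. Fix any closed triangulated surface, with any number of components of any genus. We show that, for almost every position of its vertices, the resulting structure has no trapped modes at any frequency, for any depth and any masses (Theorem 5.5). This follows from a uniqueness theorem whose geometric hypothesis concerns a single extreme point of the structure (Theorem 4.7). In particular, any structure, including those of \cite{KM2}, loses all its trapped modes when one suitable, arbitrarily small spike is attached to it. We know of no earlier uniqueness theorem of this local kind, nor of one that covers all frequencies for an arbitrary number of freely floating bodies.

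The starting point is John's observation that a weighted vertical integral of a trapped mode vanishes outside the structure. The idea that an extreme corner must produce a far field comes from the scattering theory of penetrable media, where it is due to Bl{\aa}sten, P\"aiv\"arinta and Sylvester \cite{BPS} (see also \cite{PSV,EH}). In the present problem the far field depends on one angle only, and this is too little information to control the general leading term of the potential at a corner. At a submerged corner we use the whole singular expansion and the arithmetic of its exponents. At the waterline we use a deformation of the cone. Spectral properties are carried along analytic families of cones by the method of Hillairet and Judge \cite{HJ}, which was applied to exponents of spherical triangles in \cite{HJR}.

The paper is arranged as follows. The problem and the corners are described in \S\,2, and the consequences of John's observation are derived in \S\,3. The uniqueness theorem is proved in \S\,4. In \S\,5 we show that its hypothesis holds for almost all corners and pass to polyhedral structures.

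\section{Statement of the problem}

We write $X=(\bm x,y)$, $\bm x=(x_1,x_2)$, with the $y$-axis pointing upwards. Without the bodies, water would fill $L=\{-h<y<0\}$, where $0<h\le\infty$. The bodies at rest are bounded domains $\widehat B_1,\dots,\widehat B_N$, $N\ge1$, whose closures are disjoint and lie above the bottom. We put
\[
B_k=\widehat B_k\cap L\neq\emptyset,\qquad S_k=\partial B_k\cap L,\qquad D_k=\widehat B_k\cap\{y=0\},
\]
and denote by $B$ and $S$ the unions of the $B_k$ and of the $S_k$. The water domain $W=L\setminus\overline B$ is assumed to be connected. The free surface $F=\{y=0\}\setminus\overline B$ need not be. The boundaries of $W$ and $B_k$ are assumed to admit local bi-Lipschitz flattening, and $\bm n$ is the unit normal pointing out of $W$.

\subsection{Time-harmonic problem}

Let $\omega>0$ be the frequency and $\nu=\omega^2/g$. The motion of the $k$th body is described by $\bm\chi_k=(\bm U_k,\bm\Omega_k)\in\mathbb C^6$, that is, by the field $\bm V_k=\bm U_k+\bm\Omega_k\times(X-X_k)$, where $X_k=(\bm x_k,y_k)$ is the centre of mass. The velocity potential $\varphi$ belongs to $H^1$ on bounded parts of $W$ and satisfies, in the weak sense,
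\begin{gather}
\nabla^2\varphi=0\ \text{ in }W,\qquad \partial_y\varphi=\nu\varphi\ \text{ on }F,\qquad \partial_y\varphi=0\ \text{ for }y=-h,\label{water}\\
\partial_{\bm n}\varphi=\omega\,\bm V_k\cdot\bm n\ \text{ on }S_k,\qquad k=1,\dots,N.\label{kin}
\end{gather}
The bottom condition is omitted when $h=\infty$. For a fixed body $\bm\chi_k=0$, and for a freely floating one (see \cite{John1,KM2})
\begin{equation}
\omega^2\bm E_k\bm\chi_k=-\omega\int_{S_k}\varphi\,\bigl(\bm n,(X-X_k)\times\bm n\bigr)\,\D s+g\bm K_k\bm\chi_k.\label{motion}
\end{equation}
The real symmetric matrices in \eqref{motion} are given by the quadratic forms
\begin{align*}
\bm\chi_k^{\mathsf T}\bm E_k\bm\chi_k&=\int_{\widehat B_k}\varrho_k|\bm V_k|^2\,\D X,\\
\bm\chi_k^{\mathsf T}\bm K_k\bm\chi_k&=\int_{D_k}(\bm V_k\cdot\bm e_y)^2\,\D\bm x+|\bm e_y\times\bm\Omega_k|^2\int_{B_k}(y-y_k)\,\D X .
\end{align*}
Here $\varrho_k$ is the density of the body relative to that of water, and $\bm e_y$ is the upward unit vector. The matrix $\bm E_k$ is positive definite. Of the conditions of equilibrium we need only one: the centroid of $B_k$ lies on the vertical through $X_k$.

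\plain{Definition 2.1} A function $\varphi$ has {\it finite energy} if $\nabla\varphi\in L^2(W)$ and $\varphi\in L^2(F)$. A non-zero solution $(\varphi,\bm\chi_1,\dots,\bm\chi_N)$ of the above problem in which $\varphi$ has finite energy is a {\it trapped mode}.
\medskip

A solution of the homogeneous problem that obeys the radiation condition has finite energy (see \cite{KM} and \cite[Proposition 3.2]{KM2}). Thus the absence of trapped modes means uniqueness.

Let $\Xi(y)=\E{\nu y}$ and $k_0=\nu$ if $h=\infty$. Otherwise let $\Xi(y)=\cosh k_0(y+h)$, where $k_0>0$ and $k_0\tanh k_0h=\nu$. No derivative of $\Xi$ vanishes for $y>-h$. It costs nothing to allow an incident wave and forced motions, and so we introduce a wider class of potentials.

\plain{Definition 2.2} A solution $\varphi$ of \eqref{water} and \eqref{kin}, with arbitrary $\bm\chi_k$, is {\it non-radiating} if $\varphi-A\,\Xi(y)\E{\ii k_0\bm d\cdot\bm x}$ has finite energy for some $A\in\mathbb C$ and some unit vector $\bm d\in\RR^2$.

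\subsection{Exposed corners}

A point $P\in\overline S$ is called {\it exposed} if horizontal coordinates can be chosen so that
\[
P=(0,y_P),\qquad \overline B\setminus\{P\}\subset\{x_1<0\}.
\]
It is an {\it exposed corner} if, in addition, $W$ coincides near $P$ with an open cone $C$ of one of the following two kinds. In formulae concerning $C$, the variable $X$ is measured from $P$.

\medskip
\noindent$\bullet$ {\it Submerged corner}: $y_P<0$, and $C$ is the complement of a closed cone $K$.

\noindent$\bullet$ {\it Waterline corner}: $y_P=0$ and $C=\{y<0\}\setminus K$, where $K$ is the convex trihedral cone spanned by
\begin{equation}
(-1,a,0),\quad(-1,b,0),\quad(-1,c,d),\qquad a<b,\quad d<0.\label{param}
\end{equation}
Thus two plane faces of a body meet along an edge that crosses the free surface at $P$.
\medskip

In both cases the base $\Sigma=C\cap\{|X|=1\}$ is assumed to be a Lipschitz domain on the sphere. A {\it homogeneous function of degree $\lambda$} is a function $|X|^\lambda Y(X/|X|)$ with $Y\in H^1(\Sigma)$. We call $\lambda\ge0$ an {\it exponent} of the corner if $\lambda(\lambda+1)$ is an eigenvalue of the Neumann Laplacian on $\Sigma$. The corresponding homogeneous functions are harmonic in $C$ and have zero normal derivative on the whole of $\partial C$; we call them {\it Neumann solutions}. The number $0$ is always an exponent. Below we use without further mention the local maximum estimate, valid up to a Lipschitz boundary, for harmonic functions with bounded Neumann or Robin data.

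\section{On the simple wave component of the potential}

Let $P$ be an exposed corner. Vertical lines over the half-plane $\Pi=\{x_1>0\}$ miss the structure, and so John's simple wave component
\[
w(\bm x)=\int_{-h}^0\varphi(\bm x,y)\,\Xi(y)\,\D y
\]
is defined there. The following assertion is essentially contained in \cite{John2}.

\claim{Lemma 3.1}{If $\varphi$ is non-radiating, then $w$ coincides in $\Pi$ with a constant multiple of $\E{\ii k_0\bm d\cdot\bm x}$.}

\prf Only \eqref{water} will be used, so we may subtract the plane wave and assume that the energy is finite. Outside the horizontal projection of $\overline B$, integration by parts gives
\[
k_0^2w=\nu\,\Xi(0)\varphi(\bm x,0)-\int_{-h}^0\partial_y\varphi\;\Xi'\,\D y .
\]
Hence $w$ is square integrable there. Testing \eqref{water} with $\eta(\bm x)\Xi(y)$ and using the same equality, we get $\nabla_{\bm x}^2w+k_0^2w=0$. By Rellich's lemma, $w=0$ outside a disc. By analyticity, $w=0$ in $\Pi$.
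\medskip

Thus $w$ shows no trace of the corner. This imposes conditions on the singular terms of $\varphi$.

\claim{Lemma 3.2}{Let $\varphi$ be non-radiating, and let
\[
\varphi(P+X)=p(X)+\sum_j u_j(X)+O(|X|^\beta)\quad\text{as }X\to0\text{ in }C .
\]
Here $p$ is a harmonic polynomial, the sum is finite, and $u_j$ is harmonic, homogeneous of degree $\lambda_j\in(0,\beta)$ and smooth in $(\overline C\setminus\{0\})\cap\{x_1\ge0\}$. Then, for $\sigma<\beta$, $\bm x\in\Pi$ and every multi-index $\gamma$ with $|\gamma|>\max\{\beta+1,\deg p\}$,
\begin{equation}
\sum_{\lambda_j+m=\sigma}\frac{\Xi^{(m)}(y_P)}{m!}\int y^m\,\partial_{\bm x}^\gamma u_j(\bm x,y)\,\D y=0 .\label{moments}
\end{equation}
The sum is over $j$ and integers $m\ge0$. The integral is over $\RR$ for a submerged corner and over $(-\infty,0)$ for a waterline corner.}

\prf Take $\eta\in C_0^\infty(\Pi)$. By Lemma 3.1, as $s\to+0$ we have
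\begin{multline*}
\iint\eta(\bm x)\,\partial_{\bm x}^\gamma\bigl[\varphi(P+sX)\bigr]\,\Xi(y_P+sy)\,\D y\,\D\bm x\\
=s^{|\gamma|-1}\int\eta(\bm x)\,(\partial^\gamma w)(s\bm x)\,\D\bm x=O(s^\beta).
\end{multline*}
Fix a small $r_0$. The vertical through $P$ meets $\overline B$ only at $P$. Near the rest of this vertical, $\varphi$ is smooth up to the free surface and the bottom, and its derivatives are bounded at great depth. Hence the region $|y|>r_0/s$ contributes $O(s^{|\gamma|-1})$.

In the remaining region we insert the expansion. The polynomial is annihilated by $\partial_{\bm x}^\gamma$. The remainder $R$ is harmonic. For $|y|<1$ we move the derivatives from $R$ to $\eta$, and for $|y|>1$ interior estimates give $|\partial_{\bm x}^\gamma[R(sX)]|\le\mathrm{const}\,s^\beta|y|^{\beta-|\gamma|}$. So $R$ contributes $O(s^\beta)$.

In the term with $u_j$, replace $\Xi(y_P+sy)$ by the terms of its Taylor series of order $m<\beta-\lambda_j$, the error being $O(|sy|^{\beta-\lambda_j})$, and then extend the integration to infinity. Since $|\partial_{\bm x}^\gamma u_j|\le\mathrm{const}\,(1+|y|)^{\lambda_j-|\gamma|}$ over the support of $\eta$, each step changes the result by $O(s^\beta)$. We obtain a finite linear combination of powers $s^\sigma$, $\sigma<\beta$, which is $O(s^\beta)$. Its coefficients therefore vanish. As $\eta$ is arbitrary, this is \eqref{moments}.
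\medskip

The equations of motion are needed only in the next assertion.

\claim{Lemma 3.3}{If \eqref{kin} and \eqref{motion} hold with $\varphi=0$, then $\bm\chi_k=0$.}

\prf We may take $\bm\chi_k$ real. We have $\bm V_k\cdot\bm n=0$ on $S_k$ and $\omega^2\bm E_k\bm\chi_k=g\bm K_k\bm\chi_k$. The matrix $\bm K_k$ annihilates horizontal translations, and $\bm E_k$ does not couple translations with rotations. Hence $\bm U_k$ is vertical. The divergence theorem for $(\bm V_k\cdot\bm e_y)\bm V_k$ in $B_k$ and the position of the centroid give
\[
\int_{D_k}(\bm V_k\cdot\bm e_y)^2\,\D\bm x=\int_{B_k}\bm V_k\cdot(\bm e_y\times\bm\Omega_k)\,\D X=-|\bm e_y\times\bm\Omega_k|^2\int_{B_k}(y-y_k)\,\D X .
\]
Thus $\bm\chi_k^{\mathsf T}\bm K_k\bm\chi_k=0$. Then $\bm\chi_k^{\mathsf T}\bm E_k\bm\chi_k=0$, and so $\bm\chi_k=0$.

\section{Absence of trapped modes in the presence of an exposed corner}

In this section we show that a non-radiating potential must be a polynomial, provided the corner satisfies a condition that involves only the cone $C$.

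\subsection{Submerged corners}

\plain{Definition 4.1} A cone is {\it non-resonant} if no two of its exponents differ by a non-zero integer.
\medskip

Multiple exponents are allowed. Since $0$ is an exponent, the positive exponents of a non-resonant cone are not integers.

\claim{Lemma 4.2}{Let $C$ be the cone of a submerged exposed corner, and let $u$ be harmonic in $C$ and homogeneous of degree $\lambda>0$. Suppose that, for each $m\ge0$ and all sufficiently large $l$,
\[
\int_{\RR}y^m\,\partial_{x_2}^l u\,\D y=0\quad\text{in }\Pi .
\]
Then $u$ is a polynomial.}

\prf Put $z=(x_2,y)$ and $f(z)=u(1,z)$. The cone $C$ contains $\{x_1\ge0\}\setminus\{0\}$. Hence, for some $\epsilon>0$, the function $f$ extends holomorphically to the complex ball of radius $\epsilon(1+|z|)$ about each real $z$, and is $O((1+|z|)^\lambda)$ there. Fix an integer $l_0>\lambda+2$. Cauchy's inequalities give, for all multi-indices $\gamma$ and $i=1,2$,
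\[
\bigl\|\partial_{z_i}^{|\gamma|+l_0}(z^\gamma f)\bigr\|_{L^1(\RR^2)}\le M^{|\gamma|+1}|\gamma|!
\]
with a constant $M$. So the Fourier transform of the tempered distribution $f$ satisfies
\[
|\xi_i|^{|\gamma|+l_0}\,|\partial^\gamma\widehat f(\xi)|\le M^{|\gamma|+1}|\gamma|!\quad\text{for }\xi\ne0,
\]
and is real-analytic in $\RR^2\setminus\{0\}$.

For large $l$ the function $y^m\partial_{x_2}^lf$ is integrable. By hypothesis, its Fourier transform vanishes on the line $\xi_2=0$. Thus $\partial_{\xi_2}^m\widehat f(\xi_1,0)=0$ for all $m$ and all $\xi_1\neq0$. By analyticity $\widehat f$ is supported at the origin, and so $f$ is a polynomial.

Let $f_j$ be its part of degree $j$. Then $u=\sum_jx_1^{\lambda-j}f_j(z)$ for $x_1>0$. Since $u$ is smooth across the plane $x_1=0$ for $z\neq0$, we have $f_j=0$ unless $\lambda-j$ is a non-negative integer. Hence $u$ is a polynomial for $x_1>0$, and therefore in $C$.

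\claim{Proposition 4.3}{Near a non-resonant submerged exposed corner, every non-radiating potential is a polynomial.}

\prf Near $P$ condition \eqref{kin} reads $\partial_{\bm n}\varphi=(\bm U+\bm\Omega\times X)\cdot\bm n$ with constant vectors $\bm U$, $\bm\Omega$. As $2$ is not an exponent, there is a harmonic function $u_*$, homogeneous of degree $2$, with $\partial_{\bm n}u_*=(\bm\Omega\times X)\cdot\bm n$ on $\partial C$. Separation of variables gives
\[
\varphi(P+X)=\varphi(P)+\bm U\cdot X+u_*(X)+\sum_{\lambda>0}u_\lambda(X).
\]
The sum is over distinct exponents, and $u_\lambda$ is a Neumann solution of degree $\lambda$. The series converges in $H^1$ near the vertex, and the terms with $\lambda\ge\beta$ add up to $O(|X|^\beta)$.

Apply Lemma 3.2 with arbitrarily large $\beta$. The degrees of $u_*$ and of the $u_\lambda$ are pairwise incongruent modulo $1$, so each sum \eqref{moments} has at most one term. Since $\Xi^{(m)}(y_P)\neq0$, each of these functions satisfies the hypothesis of Lemma 4.2 and is a polynomial. The degree of $u_\lambda$ is not an integer, and so $u_\lambda=0$. The proof is complete.

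\subsection{Waterline corners}

At the waterline the free-surface condition produces terms whose degrees do differ by integers, so we work with leading terms instead. Let $\bm e$ be the unit vector along the submerged edge of $K$, and let $F_C=\partial C\cap\{y=0\}$. With $P_n$ the Legendre polynomial, put
\[
Z_n(X)=|X|^nP_n\bigl(X\cdot\bm e/|X|\bigr),\qquad q_n(\bm x)=\partial_yZ_n(\bm x,0).
\]
The harmonic polynomial $Z_n$ is axisymmetric about the edge. Hence its normal derivative vanishes on the two wetted faces.

Suppose that the integer $n\ge1$ is not an exponent, and let $q(\bm x)$ be a homogeneous polynomial of degree $n-1$. We denote by $u[q]$ the unique harmonic function in $C$, homogeneous of degree $n$, with $\partial_{\bm n}u=0$ on the faces and $\partial_yu=q$ on $F_C$. For example, $u[q_n]=Z_n$.

A Neumann solution or a function $u[q]$, of degree $\lambda>0$, is called {\it silent} if
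\begin{equation}
\int_{-\infty}^0\partial_{\bm x}^\gamma u(\bm x,y)\,\D y=0\quad\text{in }\Pi\quad\text{whenever }|\gamma|>\lambda+1.\label{silent}
\end{equation}
It suffices to check this for all $\gamma$ of any one order greater than $\lambda+1$. Indeed, each integral \eqref{silent} is then a polynomial in $\bm x$ and is homogeneous of negative degree, so it vanishes. Polynomials are silent.

\plain{Definition 4.4} A waterline corner is {\it non-degenerate} if the following conditions hold.

\smallskip
\noindent(a) Its faces are not orthogonal, and no positive integer is an exponent.

\noindent(b) No non-constant Neumann solution is silent.

\noindent(c) For $n=2,3$, every silent function $u[q]$ of degree $n$ is a multiple of $Z_n$. The function $u[Z_3(\cdot,0)]$, of degree $4$, is not silent.
\medskip

We shall use Kondrat'ev's theorem \cite{Kon} (see also \cite{MR}) in the following form.

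\smallskip
\noindent(K) {\it Let $\psi$ be harmonic and of class $H^1$ near the vertex of $C$, and let $\partial_{\bm n}\psi=O(|X|^{\beta-1})$ on $\partial C$, where $\beta>0$. Then, for $0<\beta'<\beta$, the function $\psi$ is a finite sum of Neumann solutions of degrees less than $\beta'$ and a remainder $O(|X|^{\beta'})$.}
\smallskip

\noindent The usual proof applies to any Lipschitz base. One cuts $\psi$ off, takes the Mellin transform in $|X|$ and shifts the contour from $\mathrm{Re}\,\lambda=-1/2$. The operator $(-\Delta_\Sigma-\lambda(\lambda+1))^{-1}$ from $H^1(\Sigma)^*$ to $H^1(\Sigma)$ is uniformly bounded on each vertical line that is free of its poles.

We also need unique continuation from the vertex. It is obtained by Almgren's frequency method (see \cite{GL}).

\claim{Lemma 4.5}{Let $\psi$ be harmonic and of class $H^1$ near the vertex of $C$, with $\partial_{\bm n}\psi=0$ on the faces and $\partial_y\psi=\nu\psi$ on $F_C$. If $\psi=O(|X|^n)$ for every $n$, then $\psi=0$ near the vertex.}

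\prf We may take $\psi$ real. Let $C_r$ and $F_r$ be the parts of $C$ and $F_C$ where $|X|<r$, and put
\[
H=\int_{r\Sigma}\psi^2,\qquad T=\int_{F_r}\psi^2,\qquad \mathcal E=\int_{C_r}|\nabla\psi|^2-\nu T=\int_{r\Sigma}\psi\,\partial_r\psi .
\]
Difference quotients along dilations show that $X\cdot\nabla\psi$ is of class $H^1$ away from the vertex. Testing with this function, and using $X\cdot\bm n=0$ on $\partial C$, we get the second of the identities
\[
rH'=2H+2r\mathcal E,\qquad r\mathcal E'=2r\int_{r\Sigma}(\partial_r\psi)^2+\mathcal E-\nu T .
\]
The first is direct differentiation. The trace inequality gives $T\le\mathrm{const}\,(r\int_{C_r}|\nabla\psi|^2+H)$, whence $T\le\mathrm{const}\,(r\mathcal E+H)$ for small $r$. If $H(r)=0$ for such an $r$, then $\mathcal E=T=0$, and so $\psi=0$ in $C_r$.

Otherwise put $\mathcal N=1+r\mathcal E/H$, which is non-negative. The two identities and the Schwarz inequality yield $\mathcal N'\ge-\nu T/H\ge-\mathrm{const}\,\mathcal N$. Hence $\mathcal N$ is bounded as $r\to0$. Since $rH'=2\mathcal NH$, the function $H$ is bounded below by a power of $r$. This contradicts the hypothesis.

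\claim{Proposition 4.6}{Near a non-degenerate waterline exposed corner, every non-radiating potential is a polynomial.}

\prf Let $(\rho,\theta,X_3)$ be cylindrical coordinates about $\bm e$ in which the faces are $\theta=\pm\alpha/2$. Here $\alpha\in(\pi,2\pi)$ is the angle on the water side, and $\cos\alpha\ne0$ by (a). On both faces, the Neumann data $(\bm U+\bm\Omega\times X)\cdot\bm n$ of $\varphi$ are those of the harmonic polynomial
\[
p_0=\bm U\cdot X+X_3\,(\bm\Omega\times\bm e)\cdot X+(\bm\Omega\cdot\bm e)\,\frac{\rho^2\sin2\theta}{2\cos\alpha}.
\]
We construct constants $c_0,c_1,\dots$ such that the functions $\psi_n=\varphi-p_0-\sum_{m<n}c_mZ_m$ have two properties:

\smallskip
\noindent$\bullet$ $\psi_n=O(|X|^{n-\epsilon})$ for every $\epsilon>0$;

\noindent$\bullet$ the polynomial $f_n=(\partial_y-\nu)\psi_n|_{F_C}$ has no terms of degree less than $n-1$.
\smallskip

\noindent For $n=0$ they hold because $\varphi$ is bounded. Note that $\deg f_0\le2$.

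Assume them for some $n$. Let $q$ be the part of $f_n$ of degree $n-1$ (for $n=0$ we put $q=0$ and $u[q]=0$). The normal derivative of $\psi_n-u[q]$ vanishes on the faces and equals $\nu\psi_n+f_n-q=O(|X|^{n-\epsilon})$ on $F_C$. By (K),
\begin{equation}
\psi_n=u[q]+\sum_{\lambda<n+1-2\epsilon}u_\lambda+O(|X|^{n+1-2\epsilon}),\label{step}
\end{equation}
where $u_\lambda$ is a Neumann solution of degree $\lambda$.

We check that $u[q]$, if silent, is a multiple of $Z_n$. For $n=1$ this holds in any case, because $q_1$ is a non-zero constant. For $n=2,3$ it is condition (c). For $n=4$ we have $f_4=q=\nu c_3Z_3(\cdot,0)$, and so silence and (c) give $c_3=0$, $f_4=0$ and $u[q]=0$. For $n>4$ we then have $\psi_n=\psi_4$ and $q=0$.

Suppose that \eqref{step} contains non-polynomial terms. Their degrees are distinct by (a). Lemma 3.2, with $\sigma$ equal to the least of these degrees, shows that the corresponding term is silent. This is impossible for $u_\lambda$ by (b), and for $u[q]$ by the preceding paragraph. So all terms are polynomials. Hence $u_\lambda=0$ for $\lambda>0$, and $u[q]$ is silent and therefore a multiple of $Z_n$. The constant $u_0$ vanishes if $n\ge1$. Thus the explicit terms in \eqref{step} reduce to $c_nZ_n$, which defines $c_n$. Since
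\[
f_{n+1}=f_n-q+\nu c_nZ_n(\cdot,0),
\]
both properties hold for $n+1$.

We have found that $f_4=0$ and $\psi_n=\psi_4$ for all $n\ge4$. By Lemma 4.5, $\psi_4=0$ near $P$. The proof is complete.

\subsection{The uniqueness theorem}

\claim{Theorem 4.7}{Suppose that a structure has an exposed corner which is either submerged and non-resonant, or lies on the waterline and is non-degenerate. Then, for every depth and every $\omega>0$, each non-radiating potential vanishes identically. In particular, the structure has no trapped modes, whichever of its bodies float freely and whatever their distributions of mass.}

\prf By Proposition 4.3 or 4.6, $\varphi$ is a polynomial near the corner, and hence in the connected domain $W$. On $F$ it differs from $A\,\Xi(0)\E{\ii k_0\bm d\cdot\bm x}$ by a square integrable function. This is possible only if $A=0$ and $\varphi=0$ on $F$. Then $\nabla\varphi\in L^2(W)$, and so the polynomial $\varphi$ is zero. It remains to apply Lemma 3.3.
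\medskip

Definition 2.2 was chosen so that the theorem has two further immediate consequences.

\claim{Corollary 4.8}{Under the hypothesis of Theorem $4.7$, the following holds at every frequency.\\
{\rm(i)} No forced motion of the bodies with non-zero normal velocity is wave-free; that is, no such motion has a potential of finite energy.\\
{\rm(ii)} Every incident plane wave is scattered; that is, the difference between the total potential and the incident wave never has finite energy, however the bodies move.}

\plain{Remark 4.9} The proof that $\varphi=0$ uses condition \eqref{kin} only near $P$, and does not use \eqref{motion}. It therefore applies also to moored or hinged bodies, and to bodies that are flexible away from the corner.

\section{Typical corners and polyhedral structures}

It remains to prove that the conditions of \S\,4 hold for almost all cones.

\subsection{Analytic families of cones}

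Let a cone depend on a parameter $t$ ranging over a compact interval. We call the family {\it analytic} if, locally in $t$, its bases are bi-Lipschitz images of a fixed domain, and the Dirichlet and $L^2$ forms pull back to forms whose coefficients are analytic in $t$ with values in $L^\infty$. By the Rellich--Kato theorem \cite[Chapter VII]{Kato}, the exponents and the pulled-back eigenfunctions of such a family can be labelled as countably many branches, analytic on the whole interval. By the analytic Fredholm theorem, $u[q]$ is meromorphic in $t$ if $q$ is analytic in $t$ and the degree of $u[q]$ is not an exponent for some $t$.

Circular cones form an analytic family with respect to the aperture, as one sees by rescaling the polar angle. Polyhedral cones form such a family when their edge vectors depend analytically on $t$. To see this, divide the cone into simplicial cones and use maps that are linear on each of them.

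For the cones \eqref{param} we choose these maps as follows. Take a piecewise affine map of the half-plane $\{x_1=-1,\ y\le0\}$ that moves the triangle \eqref{param} and is the identity outside a bounded set. Extend it homogeneously for $x_1<0$, and by the identity for $x_1\ge0$. Elliptic estimates in a conical neighbourhood of $\{x_1\ge0\}$ then show that the integrals \eqref{silent} of an analytic branch are analytic in $t$, provided $|\gamma|>\lambda(t)+1$ throughout. For $u[q]$ they are meromorphic.

\claim{Lemma 5.1}{Let $O\subset\RR^m$ be open and connected, and let $G\subset O$ be a non-empty Borel set. Suppose that every segment in $O$ that meets $G$ has at most countably many points outside $G$. Then $O\setminus G$ has measure zero.}

\prf If a ball in $O$ contains a point of $G$, polar coordinates about this point show that almost all of the ball lies in $G$. Any two points of $O$ are joined by a chain of overlapping balls, and the assertion follows.

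\subsection{Non-resonant cones}

\claim{Proposition 5.2}{{\rm(i)} The exterior of a circular cone is non-resonant for all but countably many apertures.\\
{\rm(ii)} Let $n\ge3$. For almost all vectors $v_1,\dots,v_n$ that are the consecutive edges of a polyhedral cone $K$ with $K\setminus\{0\}$ in an open half-space, the exterior of $K$ is non-resonant.}

\prf If an analytic family contains one non-resonant cone, then all but countably many of its cones are non-resonant. Indeed, each of the countably many equations $\lambda_i(t)-\lambda_j(t)=m$, with an integer $m\ne0$, then has isolated roots.

To find one such cone, we let the {\it water} cone become narrow. Let $Q$ be a disc or a convex polygon in the plane, and let $C_\epsilon$ be the cone over $\{(1,\epsilon z):z\in Q\}$, $0<\epsilon\le1$. In the coordinates $z$, the metric of its base is $\epsilon^2g_{\epsilon^2}$, where
\[
g_t=\frac{(1+t|z|^2)\,|\D z|^2-t\,(z\cdot\D z)^2}{(1+t|z|^2)^2}.
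\]
This metric is analytic in $t$ through $t=0$, where it is Euclidean. Its Neumann eigenvalues form analytic branches $\Lambda_j(t)$, with $\Lambda_0\equiv0$ and $\Lambda_j(0)>0$ for $j\ge1$. The exponents of $C_\epsilon$ are $\lambda_0=0$ and
\[
\lambda_j(\epsilon)=-\tfrac12+\epsilon^{-1}\bigl(\Lambda_j(\epsilon^2)+\epsilon^2/4\bigr)^{1/2},\qquad j\ge1 .
\]
For $i,j\ge1$, the difference $\lambda_i-\lambda_j$ extends to an {\it odd} meromorphic function near $\epsilon=0$, and so it is not a non-zero constant. The difference $\lambda_j-\lambda_0$ is unbounded. Hence $C_\epsilon$ is non-resonant for all but countably many $\epsilon$. Taking a disc for $Q$ and varying the aperture, we obtain (i).

For (ii), consider the open set of $n$-tuples that define simple spherical polygons, with the water on a prescribed side. Let $O$ be the component containing a given cone $K$. After a rotation and rescaling of the vectors, $v_i=(-1,z_i)$, where the $z_i$ are the vertices of a simple plane polygon. This polygon can be deformed through simple polygons into a convex one \cite{CDR}, say $Q$, with the origin inside. Next we move the edges along $v_i=(t,z_i)$, $-1\le t\le1$. The spherical polygon stays simple, and at the end the water occupies $C_1$. Thus $O$ contains the cones $C_\epsilon$, and hence a non-resonant cone. The ordered exponents are continuous in $O$, so the non-resonant cones form a Borel set. Lemma 5.1 completes the proof.

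\subsection{Non-degenerate waterline corners}

Here we find one non-degenerate corner by tilting a vertical wedge. Fix $\alpha\in(\pi,2\pi)$ with $\alpha/\pi$ irrational. For $0\le\delta\le1/4$ introduce coordinates by
\begin{gather*}
x_1=X_1\cos\delta-X_3\sin\delta,\qquad x_2=X_2,\qquad y=-X_1\sin\delta-X_3\cos\delta,\\
X_1+\ii X_2=\rho\,\E{\ii\theta},
\end{gather*}
and put $C^\delta=\{|\theta|<\alpha/2,\ y<0\}$. For $\delta>0$ this cone is of the form \eqref{param}, with $\bm e$ along the $X_3$-axis, and it is symmetric in $x_2$.

Let $\vartheta$ be the angle from $\bm e$. The base of $C^\delta$ is given by $|\theta|<\alpha/2$ and $\cot\vartheta>-\tan\delta\cos\theta$. Stretching $\vartheta$ smoothly, and only away from $\vartheta=0$, shows that the family is analytic up to and including $\delta=0$. For $\delta=0$ the variables separate, and the exponents are
\begin{equation}
\mu_j+2i,\qquad \mu_j=j\pi/\alpha,\qquad i,j=0,1,2,\dots\label{wedge}
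\end{equation}
They are all simple. The corresponding Neumann solutions depend on $\theta$ through the factor $\cos\mu_j(\theta+\alpha/2)$.

\claim{Lemma 5.3}{Let $u_\delta$ be an analytic branch of non-constant Neumann solutions in $C^\delta$, or a meromorphic family $u[q]$. If $u_\delta$ is not axisymmetric about the edge for small $\delta>0$, then it is silent for at most countably many $\delta$.}

\prf Multiplying by a power of $\delta$, we make the family analytic at $\delta=0$. Put $\tau=\tan\delta$, and let $\lambda=\lambda(\tau)$ be the degree. Separation of variables near the edge gives
\begin{equation}
u_\delta|_{X_3=1}=\sum_{j\ge0}b_j(\tau)\,\rho^{\mu_j}h_j(\rho^2,\lambda)\cos\mu_j(\theta+\alpha/2),\label{edge}
\end{equation}
where $b_j$ and $h_j$ are analytic and $h_j(0,\lambda)=1$. The terms with $\mu_j>\beta$ add up to $O(\rho^\beta)$, uniformly for complex $\tau$ near $0$.

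Let $p_j\le\infty$ be the order of the zero of $b_j$ at $\tau=0$, and put
\[
\kappa=\min_{j\ge1}\,(p_j+\mu_j).
\]
This number is finite because $u_\delta$ is not axisymmetric. As $\pi/\alpha$ is irrational, the minimum is attained at a single index $j_*$. Write $p$ and $\mu$ for $p_{j_*}$ and $\mu_{j_*}$. We claim that
\begin{equation}
\mu-\lambda(0)-1\ \text{ and }\ \kappa-\lambda(0)-1\ \text{ do not belong to }\{0,1,2,\dots\}.\label{nonint}
\end{equation}
This is clear unless $\mu-\lambda(0)$ is an integer. In that case $\lambda(0)$ is irrational, so $u_\delta$ is a branch of Neumann solutions, and $\lambda(0)=\mu+2i$ by \eqref{wedge}. Then $b_{j_*}(0)\ne0$, so $p=0$ and both numbers are negative.

Fix an integer $l>\kappa+2+\max\lambda$ with $l+j_*$ even, and consider
\[
I(\tau)=\int_{-\infty}^0\partial_{x_2}^lu_\delta\big|_{\bm x=(1,0)}\,\D y .
\]
It is meromorphic for $\delta>0$. So it suffices to prove that $I$ does not vanish identically near $\tau=0$.

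On the line of integration $X_2=0$ and $X_1\cos\delta-X_3\sin\delta=1$. On its deep part we use the variable $s=X_1/X_3-\tau=(X_3\cos\delta)^{-1}$, $0<s<s_0$, with a small fixed $s_0$. The rest of the line is bounded and stays away from the faces. By elliptic regularity, its contribution is smooth in $\tau$ up to $\tau=0$. By homogeneity, the deep part contributes $(\cos\delta)^{l-\lambda-2}J(\tau)$, where
\begin{gather*}
J(\tau)=\int_0^{s_0}s^{\,l-\lambda(\tau)-2}f(\tau+s,\tau)\,\D s,\\
f(\sigma,\tau)=\partial_{X_2}^lu_\delta\big|_{(X_1,X_2,X_3)=(\sigma,0,1)} .
\end{gather*}
We show that $J$ is not smooth at $\tau=0$.

We have $\rho^{\mu_j}\cos\mu_j(\theta+\alpha/2)=\mathrm{Re}\,[\ii^j(X_1+\ii X_2)^{\mu_j}]$. Hence \eqref{edge} gives
\[
f=f_0+A_*\tau^p\sigma^{\mu-l}+R .
\]
Here $f_0$ comes from $j=0$ and is analytic. The constant $A_*$ is non-zero, because $l+j_*$ is even and $\mu$ is not an integer. By the definition of $\kappa$, there is $\epsilon\in(0,1)$ such that
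\[
|\partial_\sigma^i\partial_\tau^{i'}R|\le\mathrm{const}\,\sigma^{\kappa+\epsilon-l-i-i'}\quad\text{for small }\sigma\text{ and }0<\tau\le\sigma .
\]
For the tail of the series, this follows from interior estimates for harmonic functions and from Cauchy's inequalities in $\tau$.

The contribution of $f_0$ to $J$ is smooth. In the remaining integral we drop $R$ and replace $\lambda(\tau)$ by $\lambda(0)$. Let $M>\kappa$ be an integer. The $M$th derivative of the resulting error is bounded by a constant times
\[
\int_0^{s_0}s^{\,l-\lambda(0)-2-\epsilon/2}(\tau+s)^{\kappa+\epsilon-l-M}\,\D s=O\bigl(\tau^{\kappa-\lambda(0)-1-M+\epsilon/2}\bigr);
\]
the factor $s^{-\epsilon/2}$ absorbs $s^{\lambda(0)-\lambda(\tau)}$ and the powers of $\log s$. What is left is $A_*\tau^p$ times
\begin{multline*}
\int_0^{s_0}s^{\,l-\lambda(0)-2}(\tau+s)^{\mu-l}\,\D s\\
=\frac{\Gamma(l-\lambda(0)-1)\,\Gamma(\lambda(0)+1-\mu)}{\Gamma(l-\mu)}\,\tau^{\mu-\lambda(0)-1}+(\text{analytic in }\tau).
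\end{multline*}
For $\mu<\lambda(0)+1$ this is Euler's integral over $(0,\infty)$ minus the integral over $(s_0,\infty)$. Analytic continuation in $\mu$ extends it to all values allowed by \eqref{nonint}.

By \eqref{nonint}, $J^{(M)}(\tau)$ is therefore asymptotic to a non-zero multiple of $\tau^{\kappa-\lambda(0)-1-M}$, which is unbounded. Hence $I\not\equiv0$, and the lemma is proved.

\claim{Proposition 5.4}{The waterline corner \eqref{param} is non-degenerate for almost all $(a,b,c,d)$.}

\prf First we show that $C^\delta$ is non-degenerate, with simple exponents, for all but countably many $\delta$. Simplicity follows from that at $\delta=0$, and the faces are not orthogonal. On $y=0$ we have $X_3=-x_1\sin\delta$, and so
\begin{equation}
\partial_y\bigl[|X|^\lambda P_\lambda(\cos\vartheta)\bigr]_{y=0}=-\cos\delta\;|\bm x|^{\lambda-1}P_\lambda'\bigl(-x_1\sin\delta/|\bm x|\bigr).\label{axi}
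\end{equation}
Here $P_\lambda$ is the Legendre function. Every axisymmetric harmonic function of degree $\lambda$ in $C^\delta$ is a multiple of the function in brackets.

{\it Condition} (a). Suppose that a branch of exponents is identically equal to an integer $n\ge1$. By \eqref{wedge}, $n$ is even, and the branch $u_\delta$ starts at $Z_n$. Green's formula for $u_\delta$ and $Z_n$ on the base of $C^\delta$ shows that the integral of $u_\delta q_n$ over the arc $F_C\cap\{|\bm x|=1\}$ vanishes. Dividing by $\delta$, using \eqref{axi} and letting $\delta\to0$, we get
\[
P_n(0)P_n''(0)\int_{-\alpha/2}^{\alpha/2}\cos\theta\,\D\theta=0 .
\]
This is false, since $P_n''(0)=-n(n+1)P_n(0)\neq0$ and $\sin(\alpha/2)\ne0$. So (a) fails for only countably many $\delta$.

{\it Condition} (b). For $\delta>0$ and $\lambda>0$ the right-hand side of \eqref{axi} is not identically zero. Hence no non-constant Neumann solution is axisymmetric, and Lemma 5.3 applies to every branch.

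{\it Condition} (c). By \eqref{axi}, $q_2$ is a non-zero multiple of $x_1$, and $q_3$ is a non-zero multiple of $(1-5\sin^2\delta)x_1^2+x_2^2$. Thus $\{q_2,x_2\}$ and $\{q_3,x_1x_2,x_2^2\}$ are bases of the linear and of the quadratic forms. Further, $Z_3(\cdot,0)$ is not a multiple of $q_4$, because $P_4'=7P_3+3P_1$. So none of the functions
\[
u[x_2],\qquad u[x_1x_2],\qquad u[x_2^2],\qquad u[Z_3(\cdot,0)]
\]
is axisymmetric. By Lemma 5.3, none of them is silent outside a countable set of $\delta$. The parts of a silent function that are even and odd in $x_2$ are silent, while $u[x_1x_2]$ is odd and $u[x_2^2]$ is even. This gives (c).

Now let $O$ be the convex set of parameters in \eqref{param}, and let $G$ consist of the non-degenerate corners with simple exponents. We have just seen that $G\ne\emptyset$. It is a countable intersection of open sets, since simple eigenpairs, the functions $u[q]$ and the integrals \eqref{silent} depend continuously on the parameters.

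Consider a segment in $O$ through a point of $G$. Condition (a) and simplicity fail on it only at roots of countably many analytic functions that are non-zero at this point. For each branch of non-constant Neumann solutions, choose an order exceeding $\max\lambda+1$ on the segment. One of the integrals \eqref{silent} of this order is non-zero at the given point, and so has isolated zeros. The same argument applies to $u[Z_3(\cdot,0)]$. Finally, let $n=2$ or $3$. The linear map that takes $q$ to the integrals \eqref{silent} of $u[q]$ of order $n+2$ always annihilates $q_n\neq0$. It has rank $n-1$ at the given point. One of its minors of this size is therefore a non-zero meromorphic function on the segment, and the kernel is spanned by $q_n$ outside a discrete set. Thus Lemma 5.1 applies, and the proof is complete.

\subsection{The general polyhedral structure}

Let $\mathcal T$ be a finite triangulation of a closed surface, not necessarily connected, with $V$ vertices. A point of $\RR^{3V}$ prescribes the positions of the vertices and thereby a polyhedral surface. We are interested in the points for which this surface is embedded and is the boundary of a structure in the sense of \S\,2.

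\claim{Theorem 5.5}{For every $\mathcal T$ there is a set $\mathcal Z\subset\RR^{3V}$ of Lebesgue measure zero with the following property. A structure defined by a point outside $\mathcal Z$ has no trapped modes at any frequency. This holds for every depth, for every choice of the bodies that float freely, and for all distributions of their mass. Both assertions of Corollary $4.8$ hold for this structure as well.}

\prf Discard the positions in which some vertex lies on $y=0$. By {\it nodes} we mean the vertices with $y<0$ and the points where edges cross $y=0$. Then $\overline B$ lies in the convex hull of the nodes. Two distinct nodes have the same coordinate $x_1$ only on a null set of positions, which we also discard. The node $P$ with the largest $x_1$ is now an exposed corner.

If $P$ is a vertex, the corner is submerged. The vectors of the edges issuing from $P$ depend linearly and surjectively on the positions. By Proposition 5.2\,(ii), the corner is non-resonant outside a null set.

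If $P$ is a crossing point, the corner lies on the waterline. Its parameters \eqref{param} depend on the positions through a submersion. Indeed, moving the lower end of the edge changes $(c,d)$ arbitrarily. Moving the third vertices of the two adjacent triangles changes $a$ and $b$ independently and leaves $(c,d)$ unchanged. By Proposition 5.4, the corner is non-degenerate outside a null set.

There are finitely many possibilities for $P$, and the discarded sets depend only on $\mathcal T$. Theorem 4.7 completes the proof.

\plain{Remark 5.6} Let an arbitrary structure be given, and choose a point of $\overline S$ at which $x_1$ is largest. Inside any ball about this point, attach a spike whose submerged tip projects beyond the structure in the $x_1$-direction and is a circular cone. By Proposition 5.2\,(i) and Theorem 4.7, the new structure has no trapped modes at any frequency, unless the aperture of the tip belongs to a certain countable set. This set is the same for all structures.

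\section{Conclusion}

One exposed corner of a typical shape rules out trapped modes at all frequencies, for any number of fixed or freely floating bodies in water of finite or infinite depth. It also rules out wave-free motions and the passage of a plane wave without scattering. Hence uniqueness at every frequency holds for almost every polyhedral structure, with no assumption about moonpools, bulbs, symmetry or masses.

The exceptional cones are shown to be rare, but they are not identified, and the argument does not certify any individual cone. We do not know whether every exposed corner excludes trapping. Structures without an exposed corner, such as smooth hulls and upright boxes, are not covered. The axisymmetric trapping structures of \cite{KM2} belong to this class, so some hypothesis of the present kind is necessary.

\begin{thebibliography}{99}
\small

\bibitem{Beale} J. T. Beale, Eigenfunction expansions for objects floating in an open sea, {\it Comm. Pure Appl. Math.} {\bf 30} (1977) 283--313.

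\bibitem{BPS} E. Bl{\aa}sten, L. P\"aiv\"arinta and J. Sylvester, Corners always scatter, {\it Comm. Math. Phys.} {\bf 331} (2014) 725--753.

\bibitem{CDR} R. Connelly, E. D. Demaine and G. Rote, Straightening polygonal arcs and convexifying polygonal cycles, {\it Discrete Comput. Geom.} {\bf 30} (2003) 205--239.

\bibitem{EH} J. Elschner and G. Hu, Acoustic scattering from corners, edges and circular cones, {\it Arch. Ration. Mech. Anal.} {\bf 228} (2018) 653--690.

\bibitem{GL} N. Garofalo and F.-H. Lin, Monotonicity properties of variational integrals, $A_p$ weights and unique continuation, {\it Indiana Univ. Math. J.} {\bf 35} (1986) 245--268.

\bibitem{HJR} L. Hillairet, H. Jenne and K. Raschel, Lattice walks confined to an octant in dimension 3: (non-)rationality of the second critical exponent, arXiv:2112.03567.

\bibitem{HJ} L. Hillairet and C. Judge, Generic spectral simplicity of polygons, {\it Proc. Amer. Math. Soc.} {\bf 137} (2009) 2139--2145.

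\bibitem{John1} F. John, On the motion of floating bodies, I, {\it Comm. Pure Appl. Math.} {\bf 2} (1949) 13--57.

\bibitem{John2} F. John, On the motion of floating bodies, II, {\it Comm. Pure Appl. Math.} {\bf 3} (1950) 45--101.

\bibitem{Kato} T. Kato, {\it Perturbation Theory for Linear Operators} (Springer, 1995).

\bibitem{Kon} V. A. Kondrat'ev, Boundary problems for elliptic equations in domains with conical or angular points, {\it Trans. Moscow Math. Soc.} {\bf 16} (1967) 227--313.

\bibitem{K} N. Kuznetsov, Two-dimensional water waves in the presence of a freely floating body: conditions for the absence of trapped modes, arXiv:1503.02194.

\bibitem{LWW} N. Kuznetsov, V. Maz'ya and B. Vainberg, {\it Linear Water Waves: A Mathematical Approach} (Cambridge University Press, 2002).

\bibitem{KM} N. Kuznetsov and O. Motygin, On the coupled time-harmonic motion of water and a body freely floating in it, {\it J. Fluid Mech.} {\bf 679} (2011) 616--627.

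\bibitem{KM1} N. Kuznetsov and O. Motygin, On the coupled time-harmonic motion of deep water and a freely floating body: trapped modes and uniqueness theorems, {\it J. Fluid Mech.} {\bf 703} (2012) 142--162.

\bibitem{KM2} N. Kuznetsov and O. Motygin, Freely floating structures trapping time-harmonic water waves (revisited), arXiv:1410.6013.

\bibitem{MOT} D. Maity, V. Ocqueteau and M. Tucsnak, Scattering of water waves in presence of a partially immersed obstacle, arXiv:2611.14215.

\bibitem{MR} V. Maz'ya and J. Rossmann, {\it Elliptic Equations in Polyhedral Domains} (American Mathematical Society, 2010).

\bibitem{M} M. McIver, An example of non-uniqueness in the two-dimensional linear water wave problem, {\it J. Fluid Mech.} {\bf 315} (1996) 257--266.

\bibitem{MN} P. McIver and J. N. Newman, Trapping structures in the three-dimensional water-wave problem, {\it J. Fluid Mech.} {\bf 484} (2003) 283--301.

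\bibitem{MoM} O. V. Motygin and P. McIver, A uniqueness criterion for linear problems of wave-body interaction, {\it IMA J. Appl. Math.} {\bf 68} (2003) 229--250.

\bibitem{PSV} L. P\"aiv\"arinta, M. Salo and E. V. Vesalainen, Strictly convex corners scatter, {\it Rev. Mat. Iberoam.} {\bf 33} (2017) 1369--1396.

\bibitem{SU} M. J. Simon and F. Ursell, Uniqueness in linearized two-dimensional water-wave problems, {\it J. Fluid Mech.} {\bf 148} (1984) 137--154.

\end{thebibliography}

\end{document}
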